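# Forced symmetry and the covering problems of Hadwiger and Borsuk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of diameter 1 in $\mathbb R^d$ splits into $O(d^3e^{d/7})$ parts of smaller diameter. The base $1.1535\ldots$ improves the base $1.2247\ldots$ of Schramm and Bourgain–Lindenstrauss, and is smaller than any covering by balls can give. We also obtain exponential improvements for Hadwiger's covering problem and the minimal volume problem for bodies of constant width. Finally, every convex body with barycentre at the origin satisfies $|K\cap(-K)|\ge 0.607^d|K|$. The proof of this last bound is elementary and does not use slicing.

## 1. Introduction

Let $N(K)$ be the least number of translates of the interior of a convex body $K\subset\mathbb R^d$ needed to cover $K$. Campos, van Hintum, Morris and Tiba [CHMT], following [HSTV], bounded $N(K)$ by showing that convexity forces a certain amount of central symmetry. Gorodzha [Go] has since proved $N(K)=O(2^d d\log d)$, which gives the correct exponential rate for general bodies. We treat neighbouring problems in which the exponential rate is still unknown. Throughout, $C$ and $c$ denote positive absolute constants.

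### Borsuk's problem

Let $b(d)$ be the least number such that every set of diameter 1 in $\mathbb R^d$ can be partitioned into $b(d)$ sets of smaller diameter. Kahn and Kalai [KK] proved $b(d)\ge e^{c\sqrt d}$. The best published upper bound I know is
$$b(d)\le\big(\sqrt{3/2}+o(1)\big)^d=(1.2247\ldots+o(1))^d.$$
Schramm [S1] proved it in 1988 by bounding $N(K)$ for bodies of constant width. Bourgain and Lindenstrauss [BL] proved it by covering with balls of diameter 1. Some sets require $(2/\sqrt3-o(1))^d$ such balls [ABP], so the second method cannot give a base below $1.1547\ldots$.

**Theorem 1.** *Every set of diameter 1 in $\mathbb R^d$ can be partitioned into at most $Cd^3e^{d/7}$ sets of diameter at most $1-c$. In particular, $b(d)\le1.1536^d$ for large $d$.*

Thus Borsuk's number is exponentially smaller than the corresponding ball-covering number.

### Bodies of constant width

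For such bodies, Schramm proved $N(K)\le(\sqrt{3/2}+o(1))^d$ in [S1]. In [S2] he proved $|K|\ge(\sqrt3-1)^d|B|$, where $B$ is the ball of the same width and $\sqrt3-1=0.732\ldots$. For large $d$ there are examples with $|K|\le0.891^d|B|$ [ABNPR].

**Theorem 2.** *If $K\subset\mathbb R^d$ has constant width, then*

* *(a) $N(K)\le Cd^3e^{d/6}$, where $e^{1/6}=1.1813\ldots$;*
* *(b) $|K|\ge(\beta-o(1))^d|B|$, where $\beta=(3\sqrt3-9/2)^{1/2}=0.8343\ldots$.*

### The Kövner–Besicovitch measure

Put $\Delta(K)=\max_x|K\cap(2x-K)|/|K|$. Stein [St] proved $\Delta(K)\ge2^{-d}$, and Milman and Pajor [MP] proved this bound with $x$ at the barycentre. It was improved by a factor $e^{c\sqrt d}$ in [HSTV]. The main estimate of [CHMT], combined with the solution of the slicing problem [KL], gives $(1/2+c)^d$. The simplex, which is the conjectured minimiser, has $\Delta=(2/e+o(1))^d$ [FR].

**Theorem 3.** *If $K\subset\mathbb R^d$ is a convex body with barycentre at the origin, then*
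$$|K\cap(-K)|\ge\kappa^d|K|,\qquad \kappa=6(2/5)^{5/2}=0.6071\ldots.$$

### Scope

I do not claim that any of these constants is sharp. The bibliography of [B4] lists two informal AI-originated notes, entitled *An exponential improvement for Borsuk's problem* and *An improved upper bound for Borsuk's partition question*. I have not seen them and cannot compare constants. I therefore claim no priority for the bare fact that $\sqrt{3/2}$ can be lowered.

### Method

Theorems 1 and 2(a) use random directions, as in [S1]. If a random direction succeeds too rarely, a variational argument produces a random point of the set that is strongly correlated with a Gaussian vector. Evaluating that point at negatively correlated Gaussians gives two points that are too far apart. For Theorem 1 we also iterate the construction along a walk in the graph of nearly diametral pairs, and compare consecutive steps.

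Theorem 3 uses the fact that reflecting a factor of a convolution preserves its $L^2$ norm. The same fact underlies [Go].

## 2. Proof of Theorem 3

Let $|K|=1$ and $g(z)=|K\cap(K+z)|$. Then $g$ is even, $\max g=g(0)=1$ and $\int g=1$. By the Brunn–Minkowski inequality, $g^{1/d}$ is concave on its support. Binomial coefficients below are defined by the gamma function.

The first lemma is the classical level-set argument of Berwald and of Rogers and Shephard.

**Lemma 2.1.** *For $p\ge1$ we have $\int g^p\ge\binom{2d}{d}\big/\binom{(p+1)d}{d}$.*

*Proof.* By concavity, $v(t)=t^{-d}|\{g\ge(1-t)^d\}|$ is nonincreasing on $(0,1)$. The layer-cake formula gives
$$\binom{(p+1)d}{d}\int g^p=\mathbb E\,v(T_p),$$
where $T_p$ has density proportional to $t^d(1-t)^{pd-1}$. Since $T_p$ decreases stochastically with $p$, the right side is nondecreasing in $p$. At $p=1$ it equals $\binom{2d}d$. ∎

**Lemma 2.2.** $\displaystyle\iint g(x)g(y)g(x+y)\,dx\,dy\ge(3/4)^d\Big(\int g^{3/2}\Big)^2.$

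*Proof.* For $b\in\mathbb R^d$ put
$$H_b(z)=g(z)\,g\Big(\frac{b+z}2\Big)g\Big(\frac{b-z}2\Big),\qquad F_b(u)=g(u)^{3/2}g\Big(\frac{2b-u}3\Big)^{3/2}.$$
Given $u,u'$, let $v=(2b-u)/3$, $v'=(2b-u')/3$ and $z=(u-u')/2$. Then
$$\frac{b+z}2=\frac{u+3v'}4,\qquad \frac{b-z}2=\frac{u'+3v}4.$$
Since $g$ is even and log-concave, $H_b(z)\ge\sqrt{F_b(u)F_b(u')}$. The Prékopa–Leindler inequality gives $\int H_b\ge\int F_b$.

Now integrate over $b$. The integral in the lemma equals $2^{-d}\iint H_b$, while $\iint F_b=(3/2)^d(\int g^{3/2})^2$. ∎

**Lemma 2.3.** *The function $r=1_K*1_K*1_K$ satisfies $r(3x)\le(9/8)^d|K\cap(2x-K)|^2$.*

*Proof.* Translate so that $x=0$, and put $S=K\cap(-K)$. A change of variables with Jacobian 1 gives
$$r(0)=\int|D_v|\,dv,\qquad D_v=\{z\in K:\ -z/2+v\in K,\ -z/2-v\in K\}.$$
Let $z,z'\in D_v$ and $w=(z-z')/2$. For both signs,
$$\tfrac23(w\pm v)=\tfrac13z+\tfrac23(-z'/2\pm v)\in K.$$
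Exchanging $z$ and $z'$ shows that $w\pm v\in\frac32S$. By Brunn–Minkowski, $|D_v|\le|\frac12(D_v-D_v)|$. Therefore
$$r(0)\le\big|\{(v,w):\ w+v,\ w-v\in\tfrac32S\}\big|=2^{-d}(3/2)^{2d}|S|^2.\qquad∎$$

We have $\int r=1$ and $\int r^2=(g*g*g)(0)$, which is the integral in Lemma 2.2. Since $\sup r\ge\int r^2$, the three lemmas and Stirling's formula give
$$\Delta(K)\ge(2/3)^{d/2}\binom{2d}d\Big/\binom{5d/2}{d}=(\kappa+o(1))^d.\tag{1}$$

A tensor-power argument moves the centre to the barycentre and removes the error term. Suppose that $K$ has barycentre 0, put $S=K\cap(-K)$, and let
$$K_m=\{(x_1,\dots,x_m)\in K^m:\ x_1+\dots+x_m=0\}.$$
Use $x_1,\dots,x_{m-1}$ as coordinates, so that $K_m$ is a convex body in $\mathbb R^{d(m-1)}$.

Permutations of the $m$ vectors preserve $K_m$ and preserve volume, and their only common fixed point is 0. Hence the log-concave function $x\mapsto|K_m\cap(2x-K_m)|$ is maximal at 0. Its value there is at most $|S|^{m-1}$.

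Also $|K_m|=f(0)$, where $f=1_K^{*m}$ is a centred log-concave density supported on $mK$. Fradelizi's inequality [Fr] states that every centred log-concave density on $\mathbb R^d$ satisfies $f(0)\ge e^{-d}\sup f$. Thus $|K_m|\ge(em)^{-d}$. Applying (1) to $K_m$ gives
$$|S|^{m-1}\ge(\kappa+o(1))^{d(m-1)}(em)^{-d}\qquad(m\to\infty).$$
Taking $(m-1)$-th roots proves Theorem 3. ∎

## 3. A lemma on the Gaussian measure of cones

From now on $G$ is a centred Gaussian vector in $\mathbb R^d$ with covariance $I/d$. For random vectors, write $\langle X,Y\rangle=\mathbb E\,X\cdot Y$ and $\|X\|^2=\langle X,X\rangle$. Thus $\|G\|=1$.

Let $V=V(G,\xi)$ be a bounded random vector, where $\xi$ is independent of $G$. For fixed $\xi$, expand $V$ in Hermite polynomials of $G$. This gives an orthogonal decomposition $V=\sum_{j\ge0}V_j$ by degree.

For $t\in[-1,1]$, call $G'$ *$t$-correlated* with $G$ if $G'=tG+\sqrt{1-t^2}\,G''$, where $G''$ is a fresh copy of $G$. Mehler's formula states that
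$$\mathbb E[V_j(G',\xi)\mid G,\xi]=t^jV_j(G,\xi).\tag{2}$$
See [Nu, Chapter 1] for this and for the Wiener–Itô expansion used below. Define
$$A_j(V)=\big\|\mathbb E[V_j\mid G]\big\|^2,\qquad Z_j(V)=\|V_j\|^2-A_j(V),\qquad w(V)=\langle V,G\rangle.$$
The numbers $A_j,Z_j$ are nonnegative and have total sum $\|V\|^2$. Also $w(V)^2\le A_1(V)$. Finally, put
$$L(V)=A_0+0.435A_1+0.289A_2-0.85(Z_0+Z_1).$$

**Lemma 3.1.** *Let $d\ge2$ and $0<\rho\le1$, and let $U\subset\mathbb R^d\setminus\{0\}$ be finite and nonempty. Then either*
$$\mathbb P(G\cdot u<0\text{ for all }u\in U)\ge\frac{e^{-\rho d/2}}{3d^2},\tag{3}$$
*or there is a $U$-valued random vector $V=V(G,\xi)$ with $w(V)\ge0$ and $w(V)^2\ge\rho L(V)$.*

*Proof.* Let $(B_t)_{0\le t\le1}$ be Brownian motion with covariance $tI/d$ and natural filtration $(\mathcal F_t)$, and take $G=B_1$. We use the following consequence of Girsanov's theorem, which goes back to Föllmer (see [Le]). For a bounded adapted process $(u_t)$, the relative entropy of the law of $G+\int_0^1u_t\,dt$ with respect to that of $G$ is at most $\frac d2\int_0^1\|u_t\|^2dt$.

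For an $\mathcal F_1$-measurable vector $M$ with values in $\operatorname{conv}U$, put
$$M_t=\mathbb E[M\mid\mathcal F_t],\qquad Q(M)=\int_0^1\|M_t\|^2dt,\qquad \Phi(M)=\langle M,G\rangle-\sqrt{\rho Q(M)}.$$
These vectors form a closed bounded convex subset of $L^2$, on which $\Phi$ is concave and continuous. So $\Phi$ has a maximiser $M$.

**Case 1: $\Phi(M)<0$.** Then $M\ne0$, so $Q(M)>0$. Let
$$\theta=G-\sqrt{\rho/Q(M)}\int_0^1M_t\,dt.$$
Its relative entropy with respect to $G$ is at most $\rho d/2$. The first-order condition at $M$ says that every competitor $M'$ satisfies
$$\langle M',\theta\rangle\le\langle M,\theta\rangle=\Phi(M)<0.$$
Put $h(z)=\max_{u\in U}u\cdot z$. Choosing $M'\in U$ to maximise $M'\cdot\theta$ gives $\mathbb E\,h(\theta)<0$.

Let $F(t)=\mathbb P(h(G)\le t)$. By Prékopa's theorem, $-\log F$ is convex, and it is nonincreasing. Put $\alpha=1-1/d$. Since $\mathbb P(F(h(G))\le s)\le s$, we have $\mathbb E\,F(h(G))^{-\alpha}\le d$. Jensen's inequality and the variational inequality for relative entropy now give
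$$-\alpha\log F(0)\le\mathbb E\big[-\alpha\log F(h(\theta))\big]\le\rho d/2+\log d.$$
Thus $-\log F(0)\le\rho d/2+1+2\log d$. As $\mathbb P(h(G)=0)=0$, this implies (3).

**Case 2: $\Phi(M)\ge0$.** Let $\xi$ consist of the bridge $(B_t-tG)_t$ and an independent uniform random variable. Then $\xi$ is independent of $G$. Use the uniform variable to choose $V\in U$ with $\mathbb E[V\mid\mathcal F_1]=M$. Then $w(V)\ge\sqrt{\rho Q(M)}$, so it suffices to show $Q(M)\ge L(V)$.

Write the Wiener–Itô expansion as $M=\sum_jM^{(j)}$. For $j\ge1$, the term $M^{(j)}$ is an iterated Itô integral of a tensor-valued kernel $f_j$ on the simplex $0<t_1<\dots<t_j<1$. Let $\operatorname{av}$ denote the average over this simplex, and normalise the kernels so that $\|M^{(j)}\|^2=\operatorname{av}|f_j|^2$. Conditioning on $\mathcal F_t$ restricts the kernel to $t_j\le t$. Hence
$$Q(M)\ge A_0(V)+\sum_{j=1}^2\operatorname{av}\big[(1-t_j)|f_j|^2\big].$$

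Hermite polynomials of degree $j$ in $G$ are iterated integrals of order $j$ with constant kernels. So $A_j(V)\le|\operatorname{av}f_j|^2$, and Cauchy–Schwarz gives
$$A_j(V)\le J_j\operatorname{av}\big[(1.85-t_j)|f_j|^2\big],\qquad J_j=\int_0^1\frac{jt^{j-1}}{1.85-t}\,dt.$$
Here $J_1=\log(37/17)<1/1.285$ and $J_2=3.7J_1-2<1/1.139$. Therefore
$$Q(M)\ge A_0+0.435A_1+0.289A_2-0.85\sum_{j=1}^2\big(\|M^{(j)}\|^2-A_j\big).$$

The last sum is the squared norm of the projection of $V$ onto the part of the first two Wiener chaoses that is orthogonal to functions of $G$. This part is spanned by the first two chaoses of the bridge, together with products of a linear function of $G$ and a first-chaos element of the bridge. All of these have degree at most 1 in $G$ and conditional mean zero given $G$. The sum is therefore at most $Z_0+Z_1$. ∎

## 4. Proof of Theorem 2(a)

**Lemma 4.1.** *Let $d\ge2$, and let $U\subset\mathbb R^d$ be a compact set of unit vectors with all inner products at least $0.496$. Then*
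$$\mathbb P(G\cdot u<0\text{ for all }u\in U)\ge e^{-d/6}/(3d^2).$$

*Proof.* Suppose first that $U$ is finite and the conclusion fails. Lemma 3.1 with $\rho=1/3$ gives a $U$-valued $V$ with $3A_1-L(V)\ge0$.

Let $G'$ be $(-0.8)$-correlated with $G$, and let $\xi'$ be a fresh copy of $\xi$. By (2),
$$\sum_j(-0.8)^jA_j=\langle V(G,\xi),V(G',\xi')\rangle\ge0.496.$$
Consequently
$$3A_1-L(V)+1.98\sum_j(-0.8)^jA_j>0.982.$$
On the left, the coefficients of $A_0,A_1,A_2$ are $0.98$, $0.981$ and $0.9782$. All other $A_j$ and all $Z_j$ have coefficient at most $0.85$. This contradicts $\sum_j(A_j+Z_j)=1$.

For compact $U$, pass to the limit along increasing finite sets with dense union. The boundary of the limiting convex cone has measure zero, and its interior points satisfy the strict inequalities. ∎

Let $K$ have constant width 1. If $u$ is an outer unit normal at $x\in\partial K$, then $x-u\in K$. Thus unit normals $u,u'$ at points $x,x'$ satisfy $|u-u'|\le1+|x-x'|$.

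Cover $\partial K$ by $C^d$ compact subsets of diameter at most $0.003$. The unit normals at the points of any one subset satisfy the hypothesis of Lemma 4.1. A direction *illuminates* a boundary point if it has negative inner product with every outer normal there. By the union bound, with positive probability $O(d^3e^{d/6})$ independent Gaussian directions illuminate all of $\partial K$.

By Boltyanski's theorem, the least number of directions illuminating $\partial K$ equals $N(K)$. This proves Theorem 2(a). ∎

## 5. Proof of Theorem 1

**Proposition 5.1.** *There is an absolute constant $\varepsilon\in(0,1)$ with the following property. Let $d\ge2$, and let $\mathcal X\subset\mathbb R^d$ be a finite set of unit vectors with all inner products at least $-\varepsilon$. Join $x$ and $y$ when $x\cdot y\le\varepsilon$. Then this graph has chromatic number at most $Cd^2e^{d/7}(1+\log|\mathcal X|)$.*

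*Deduction of Theorem 1.* Let $A\subset\mathbb R^d$ have diameter 1. By Jung's theorem we may assume that $|x|^2\le1/2$ on $A$. Put $\delta=\varepsilon/6$, and take a $\delta$-net of $A$, contained in $A$, with at most $(3/\delta)^d$ points.

Split the net into $O(1/\delta)$ groups, on each of which $\eta(x)=\sqrt{1/2-|x|^2}$ varies by at most $\delta$. The unit vectors $\hat x=\sqrt2\,(x,\eta(x))\in\mathbb R^{d+1}$ satisfy
$$\hat x\cdot\hat y=1-|x-y|^2-(\eta(x)-\eta(y))^2.$$
Within a group this is at least $-\varepsilon$, and it is at most $\varepsilon$ whenever $|x-y|\ge1-3\delta$.

Apply Proposition 5.1 to each group. This splits the net into $O(d^3e^{d/7})$ sets of diameter less than $1-3\delta$. Assigning each point of $A$ to a net point within distance $\delta$ gives parts of diameter at most $1-\delta$. ∎

We now prove the proposition. Implied constants in $O(\varepsilon)$ are absolute.

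### 5.1. Reduction to a peeling statement

Let $x\in W\subset\mathcal X$, and let $\ell$ be an integer with $0\le\ell\le1/\varepsilon$. Say that $x$ is *$\ell$-bad in $W$* if there is a random vector $Y(G,\xi)$, taking values among the neighbours of $x$ in $W$, such that
$$\ell\varepsilon\le w(Y)<(\ell+1)\varepsilon,\qquad w(Y)^2\ge\tfrac27\big(1-2\varepsilon+L(Y)\big).\tag{4}$$
This property is preserved when $W$ is enlarged. For fixed $\ell$, define
$$W_0=\mathcal X,\qquad W_{i+1}=\{x\in W_i:\ x\text{ is $\ell$-bad in }W_i\}.$$

**Claim.** *If $\varepsilon$ is a sufficiently small absolute constant and $T=\lceil1/\varepsilon\rceil+1$, then $W_T=\emptyset$ for every $\ell$.*

Assume the claim. For each $\ell$, the layers $W_i\setminus W_{i+1}$ partition $\mathcal X$ into at most $T$ sets. Take the common refinement of these partitions over all $\ell$. It has a bounded number of classes, and no vertex is $\ell$-bad in its own class for any $\ell$.

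Let $x$ lie in a class $W$. Then
$$\mathbb P(G\cdot x>G\cdot y\text{ for all neighbours }y\in W\text{ of }x)\ge p_0:=\frac{e^{-d/7}}{3d^2}.\tag{5}$$
Indeed, suppose (5) fails. Apply Lemma 3.1 with $\rho=2/7$ to the vectors $y-x$, and write the resulting vector as $V=Y-x$. Then $w(V)=w(Y)\in[0,1]$ and
$$A_0(V)=|\mathbb EY-x|^2\ge1-2\varepsilon+A_0(Y).$$
All the other weights of $V$ and $Y$ agree. So $x$ is $\ell$-bad in $W$ for some $\ell$, a contradiction.

Take $\lceil p_0^{-1}(1+\log|\mathcal X|)\rceil$ independent copies of $G$. By the union bound, with positive probability every vertex satisfies the event in (5) for at least one copy. Colour each vertex by its class and the first such copy. Adjacent vertices receive different colours, which proves the proposition.

### 5.2. An almost stationary walk

It remains to prove the claim. Suppose that $X_0\in W_T$.

A *state* is a pair $(i,x)$ with $1\le i\le T$ and $x\in W_{T-i+1}$. For each state, choose a function $f((i,x),\cdot,\cdot)$ witnessing that $x$ is $\ell$-bad in $W_{T-i}$. Using independent copies $(G_i,\xi_i)$ of $(G,\xi)$, define a walk by
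$$X_i=f\big((i,X_{i-1}),G_i,\xi_i\big).$$

Let $I$ be uniform on $\{1,\dots,T-1\}$ and independent of the walk. Put
$$\omega=(I,X_{I-1}),\qquad\omega'=(I+1,X_I),\qquad X=X_I,$$
and rename $(G_I,\xi_I)$ as $(G,\xi)$. We use only the following facts.

* The variables $\omega,G,\xi$ are independent, and $X=f(\omega,G,\xi)$.
* The state $\omega'$ is a function of $(\omega,G,\xi)$, and every value of $f(\omega',\cdot,\cdot)$ is a neighbour of $X$.
* The laws of $\omega$ and $\omega'$ are at total variation distance $1/(T-1)\le\varepsilon$.

Write $f_\omega=f(\omega,\cdot,\cdot)$. Let $p(G)=\mathbb E[X\mid G]$, with Hermite expansion $\sum_jp_j(G)$, and define
$$a_j=\|p_j(G)\|^2,\qquad n_j=\mathbb E_\omega A_j(f_\omega)-a_j,\qquad z_j=\mathbb E_\omega Z_j(f_\omega).$$
These numbers are nonnegative, by Jensen's inequality in the case of $n_j$. Since $|X|=1$,
$$\sum_{j\ge0}(a_j+n_j+z_j)=1.\tag{6}$$

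### 5.3. Three inequalities

**First inequality.** All the numbers $w(f_\omega)$ lie in an interval of length $\varepsilon$. Hence
$$a_1\ge\big(\mathbb E\,w(f_\omega)\big)^2\ge\mathbb E\,w(f_\omega)^2-\varepsilon^2.$$
Averaging (4) gives
$$a_1-\tfrac27\big[(a_0+n_0)+0.435(a_1+n_1)+0.289(a_2+n_2)-0.85(z_0+z_1)\big]\ge\tfrac27-O(\varepsilon).\tag{7}$$

**Second inequality.** Evaluate $f$ at fresh copies of $\omega$ and $\xi$, and at a Gaussian that is $(-0.62)$-correlated with $G$. The result lies in $\mathcal X$, so its inner product with $X$ is at least $-\varepsilon$. By (2),
$$\sum_j(-0.62)^ja_j\ge-\varepsilon.\tag{8}$$

**Third inequality.** The next step of the walk is nearly orthogonal to $X$, and so nearly minimises the inner product with $X$. We test this by perturbing $X$ against the noise that drives the next step.

Let $H,H',H''$ be fresh copies of $G$, and let $\xi'$ be a fresh copy of $\xi$. Define
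$$X'=f\big(\omega,\ 0.9\,G-0.35\,H+\sqrt{0.0675}\,H',\ \xi\big),\qquad Y=f\big(\omega',\ 0.8\,H+0.6\,H'',\ \xi'\big).$$
Both Gaussian arguments have the law of $G$. Put $R=X'-1.1X$. Since $Y\cdot X'\ge-\varepsilon$ and $Y\cdot X\le\varepsilon$,
$$\langle Y,R\rangle\ge-2.1\varepsilon.$$

The vectors $Y$ and $R$ are conditionally independent given $\mathcal G=\sigma(\omega,G,\xi,H)$. Set
$$\tilde Y=\mathbb E[Y\mid\mathcal G]-\mathbb E[Y\mid H],\qquad\tilde R=\mathbb E[R\mid\mathcal G]-\mathbb E[R\mid H].$$
Then
$$\langle Y,R\rangle=\big\langle\mathbb E[Y\mid H],\mathbb E[R\mid H]\big\rangle+\langle\tilde Y,\tilde R\rangle.$$

We compute with (2). The state $\omega'$ is independent of $H$. Since $|f|=1$, replacing its law by that of $\omega$ costs $O(\varepsilon)$. Thus
$$\mathbb E[Y\mid H]=\sum_j0.8^jp_j(H)+O(\varepsilon),\qquad \mathbb E[R\mid H]=\sum_j(-0.35)^jp_j(H)-1.1\,\mathbb EX,$$
where the error is measured in $L^2$. It follows that
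$$\big\langle\mathbb E[Y\mid H],\mathbb E[R\mid H]\big\rangle=\sum_j(-0.28)^ja_j-1.1a_0+O(\varepsilon).$$
Similarly, $\|\mathbb E[Y\mid\mathcal G]\|^2=\sum_j0.64^j(a_j+n_j)+O(\varepsilon)$, so
$$\|\tilde Y\|^2=\sum_j0.64^jn_j+O(\varepsilon).$$

Since $0.9^2+0.35^2=0.9325$, we also have
$$\|\mathbb E[X'\mid\mathcal G]\|^2=\sum_j0.9325^j(a_j+n_j+z_j),\qquad\langle X',X\rangle=\sum_j0.9^j(a_j+n_j+z_j).$$
Put $D_j=0.9325^j-2.2\cdot0.9^j+1.21$. Then
$$\|\tilde R\|^2=\sum_jD_j(a_j+n_j+z_j)-0.01a_0-\sum_{j\ge1}0.1225^ja_j.$$

Finally, $0.72^2<4\cdot0.569\cdot0.228$, so
$$0.72\langle\tilde Y,\tilde R\rangle\le0.569\|\tilde Y\|^2+0.228\|\tilde R\|^2.$$
Combining these formulas yields
$$\begin{aligned}&0.72\Big[\sum_j(-0.28)^ja_j-1.1a_0\Big]+0.569\sum_j0.64^jn_j\\&\qquad+0.228\Big[\sum_jD_j(a_j+n_j+z_j)-0.01a_0-\sum_{j\ge1}0.1225^ja_j\Big]\ge-O(\varepsilon).\end{aligned}\tag{9}$$

### 5.4. The contradiction

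Add (7), (9) and $0.643$ times (8). The right side is $2/7-O(\varepsilon)$. The left side is a linear form in the $a_j,n_j,z_j$. We check that all of its coefficients are at most $0.2856$.

We have $D_0=0.01$, $D_1=0.1625$ and $D_2=0.29755625$. For $j\le2$ the coefficients, rounded up, are as follows.

| | $j=0$ | $j=1$ | $j=2$ |
|---|---|---|---|
| $a_j$ | 0.28529 | 0.28458 | 0.28547 |
| $n_j$ | 0.28557 | 0.27693 | 0.21834 |
| $z_j$ | 0.24514 | 0.27991 | 0.06785 |

For $j\ge3$ we have $0.643\cdot0.62^j+0.72\cdot0.28^j\le0.65\cdot0.64^j$. So each of the three coefficients is at most
$$0.65\cdot0.64^j+0.228D_j=0.27588+0.228\cdot0.9^j\,\psi(j),$$
where
$$\psi(j)=\Big(\frac{0.9325}{0.9}\Big)^j+\frac{0.65}{0.228}\Big(\frac{0.64}{0.9}\Big)^j-2.2.$$

The function $\psi$ is convex, with $\psi(3)<-0.06$ and $\psi(20)<-0.16$. This settles $3\le j\le20$.

For $j\ge20$, the middle term of $\psi$ is less than $0.01$. Put $y=0.9325^j$, so that $0.9^j\ge y^{1.51}$. Then
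$$0.9^j\psi(j)\le y-2.19\,y^{1.51}\le\frac{0.51}{1.51}\,(2.19\cdot1.51)^{-1/0.51}<0.04.$$
So these coefficients are at most $0.285$.

By (6), we conclude that $2/7-O(\varepsilon)\le0.2856$. Since $2/7>0.2857$, this is false for small $\varepsilon$. This proves the claim, Proposition 5.1 and Theorem 1. ∎

## 6. Proof of Theorem 2(b)

Let $K$ have constant width 1. Then $K$ is the intersection of the unit balls centred at its points. So $-z\in K$ exactly when
$$P(z):=\max_{y\in K}|y+z|^2\le1.$$
Write $P(z)=|z|^2+2\varphi(z)$, where $\varphi(z)=\max_{y\in K}(y\cdot z+|y|^2/2)$. The function $\varphi$ is convex and Lipschitz. For almost every $z$, the maximiser is $\nabla\varphi(z)$.

Fix $\lambda>0$, choose $b$ to minimise $\mathbb E\,P(b+\lambda G)$, and put $Y=\nabla\varphi(b+\lambda G)\in K$. Differentiating in $b$ gives $b=-\mathbb EY$. Let
$$p(G)=Y-\mathbb EY,\qquad q=\|p(G)\|^2,\qquad w=\langle p(G),G\rangle.$$
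Then
$$\mathbb E\,P(b+\lambda G)=q+2\lambda w+\lambda^2.\tag{10}$$

Let $G_t$ be $t$-correlated with $G$, and set
$$\Gamma(t)=\langle p(G),p(G_t)\rangle=\sum_{j\ge1}A_j(p)\,t^j.$$
This function is nondecreasing on $[-1,1]$. Indeed, if $\varphi$ is smooth with bounded Hessian, Gaussian integration by parts gives
$$\Gamma'(t)=d^{-1}\,\mathbb E\operatorname{tr}\big(Dp(G)\,Dp(G_t)\big)\ge0,$$
because both matrices are positive semidefinite. The general case follows by mollifying $\varphi$.

The even coefficients of $\Gamma$ sum to $(q+\Gamma(-1))/2$, and $A_1(p)\ge w^2$. Hence
$$\Gamma(-1)\le\Gamma(-1/\sqrt3)\le-\frac{w^2}{\sqrt3}+\frac{q+\Gamma(-1)}6.$$
On the other hand, $|p(G)-p(-G)|\le1$ gives $\Gamma(-1)\ge q-\frac12$. Together these imply $q\le\frac58-\frac{\sqrt3}2w^2$. Substituting in (10) and maximising over $w$, we get
$$\mathbb E\,P(b+\lambda G)\le\frac58+\Big(1+\frac2{\sqrt3}\Big)\lambda^2.$$

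If $2\lambda<\beta$, the right side equals $1-\eta$ for some $\eta>0$ independent of $d$. By Markov's inequality, $\mathbb P(-\lambda G\in K+b)\ge\eta$.

Among sets of a given Gaussian measure, a centred ball has the least volume. Since $|G|\to1$ in probability, a centred ball that contains $\lambda G$ with probability at least $\eta$ has radius at least $\lambda-o(1)$. Thus $|K|\ge(2\lambda-o(1))^d|B|$, where $B$ has radius $1/2$. Letting $2\lambda\uparrow\beta$ completes the proof. ∎
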